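\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}\newcommand{\BB}{\mathbb B}
\newcommand{\cA}{\mathcal A}\newcommand{\cR}{\mathcal R}\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cH}{\mathcal H}
\newcommand{\gt}{\mathsf t}\newcommand{\gu}{\mathsf u}\newcommand{\gs}{\mathsf s}
\newcommand{\gp}{\mathsf p}\newcommand{\gd}{\mathsf d}\newcommand{\rr}{\mathsf r}
\newcommand{\gW}{\mathsf W}\newcommand{\gL}{\mathsf L}\newcommand{\gV}{\mathsf V}\newcommand{\gJ}{\mathsf J}
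\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Separatrices that cannot be connected in the $C^r$-topology\\ and robustly isolated ergodic measures on homoclinic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every closed manifold of dimension at least $11$ and for every large $r$, including $r=\infty$, we construct a $C^r$-open set of vector fields with a homoclinic class that contains a hyperbolic singularity and one of its separatrices. No vector field in this set connects the separatrix to a critical element, and the Dirac measure of the singularity is always isolated among ergodic measures. Thus the $C^r$ version of Bonatti's conjecture on the density of periodic measures in a homoclinic class, proved for geometric Lorenz attractors by Shi, Tian and Wang, is false for general vector fields. The proof builds a singular return map that reproduces itself at smaller scales and corrects smooth perturbations as it does so.
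\end{abstract}

\section{Introduction}

The description of $C^1$-generic dynamics rests on the closing lemma of Pugh~\cite{Pugh}, the ergodic closing lemma of Ma\~n\'e~\cite{Mane} and the connecting lemmas of Hayashi~\cite{Hay} and Bonatti--Crovisier~\cite{BC}. For $r\ge2$, closing lemmas in the $C^r$-topology are known in special settings~\cite{AI,CP,GS}. Obstructions were found by Gutierrez~\cite{Gu} on the punctured torus and by Herman~\cite{He} within a class of Hamiltonian flows. Berger~\cite{Be} showed that bifurcations can be frozen in locally generic finite-parameter families.

Shi, Tian and Wang~\cite{STW} proved a $C^r$-connecting lemma for geometric Lorenz attractors: an arbitrarily small perturbation joins a separatrix of the singularity to any critical element of the attractor. They use the expansion of the return map, which amplifies a small displacement of the separatrix until it sweeps the cross section. This leaves open whether such connections can be made inside an arbitrary homoclinic class. We show that they cannot.

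Let $\mathscr X^r(M)$ be the space of $C^r$ vector fields on a closed manifold $M$. A \emph{critical element} is a singularity or a periodic orbit. The \emph{homoclinic class} $H(p)$ of a hyperbolic periodic point $p$ is the closure of the transverse intersections of the invariant manifolds of its orbit.

\begin{theoremalph}\label{A}
Let $\dim M\ge11$. There is $r_0$ such that, for every $r_0\le r\le\infty$, there is a non-empty open set $\mathcal U\subset\mathscr X^r(M)$ with the following property. Every $X\in\mathcal U$ has a hyperbolic singularity $\sigma$ with $\dim W^u(\sigma)=1$, a branch $\Gamma$ of $W^u(\sigma)\setminus\{\sigma\}$ and a hyperbolic periodic point $p$, all given by continuation, such that:
\begin{enumerate}
\item $\Gamma\cup\{\sigma\}\subset H(p)$;
\item $\Gamma$ accumulates on $\sigma$ in forward time, but it meets the stable manifold of no critical element.
\end{enumerate}
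\end{theoremalph}

\begin{remark}
(1) The stable manifolds of $p$ and $\sigma$ both accumulate on $\Gamma$, yet no $C^r$-small perturbation, local or global, connects $\Gamma$ to either.

(2) The stable eigenvalues of $\sigma$ are stronger than the unstable one, as in Rovella's attractors~\cite{Ro}. Those persist in a measure-theoretic sense, whereas $\mathcal U$ is open.
\end{remark}

\subsection{The space of ergodic measures}

For a compact invariant set $\Lambda$, write $\cM_{per}(\Lambda)\subset\cM_{erg}(\Lambda)\subset\cM_{inv}(\Lambda)$ for the periodic, ergodic and invariant probability measures on $\Lambda$, with the weak* topology. On a hyperbolic basic set the periodic measures are dense and the ergodic ones form a path connected space~\cite{Si1,Si2}. See~\cite{ABC,GP} for extensions to isolated homoclinic classes. Bonatti~\cite[Conjecture 2]{Bo} conjectured that, $C^1$-generically, every ergodic measure on a homoclinic class is a limit of periodic measures of that class.

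For vector fields, the Dirac measures of singularities are the new difficulty. It is shown in~\cite{STW} that $\delta_\sigma$ is isolated in $\cM_{erg}$ for a $C^r$-dense set of geometric Lorenz attractors. For $C^r$-generic ones, Bonatti's conclusion holds and $\cM_{erg}$ is path connected. In our examples the isolation is an open property.

\begin{theoremalph}\label{B}
Let $X\in\mathcal U$. For every $\epsilon>0$ there is a neighborhood $O$ of $\sigma$ such that $\mu(O)<\epsilon$ for every ergodic measure $\mu\ne\delta_\sigma$ of $X$. Consequently $\delta_\sigma$ is isolated in $\cM_{erg}(M)$, the space $\cM_{erg}(H(p))$ is not connected, and
\[
\overline{\cM_{per}(H(p))}\subsetneq\overline{\cM_{erg}(H(p))}\subsetneq\cM_{inv}(H(p)).
\]
\end{theoremalph}

\begin{remark}
So neither the connecting lemma nor the generic theorem of~\cite{STW} extends to general homoclinic classes. We do not claim that $H(p)$ is an attractor, and we do not estimate $r_0$. The original $C^1$ conjecture is not affected.
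\end{remark}

The return map is a machine that simulates a small copy of itself. During the simulation it samples the perturbation at finitely many points and applies the opposite perturbation. The perturbations therefore remain small under arbitrarily many renormalizations, and the separatrix has the same itinerary for all of them.

Several ideas come from elsewhere. Self-simulation with error correction is due to G\'acs~\cite{Ga}; see also~\cite{DRS}. Computation by smooth maps appears in Moore~\cite{Mo}. Cancelling systematic errors by repeating a gate in different frames is the principle of~\cite{KV}. Building maps from commutators of shears follows~\cite{AL,BoC}, and renormalizations are programmed in a related way in~\cite{Tu,BGH}. The isolation argument adapts the comparison of sojourn times in~\cite{STW}.

\subsection*{Organization of the paper}
Section~\ref{s2} sets up a calculus of first-order errors. Section~\ref{s3} constructs the return map and proves Theorem~\ref{A}. Theorem~\ref{B} is proved in Section~\ref{s4}. The appendices contain the proofs of Propositions~\ref{syn} and~\ref{int}.

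\section{Preliminary}\label{s2}

Put $n=\dim M-1\ge10$. We use integers $j,a,D,r,A$ and a vector $\rho^*$, all fixed before a large integer $q$. Set
\[
Q=8^q,\qquad \tau=Q^{-1},\qquad \delta=Q^{-a},\qquad \lambda=\delta^3 .
\]
The letter $C$ denotes constants that depend \emph{only on $n$}. \emph{Bounded} means bounded independently of $q$. We write $x\lesssim y$ if $x\le q^Ky$ for large $q$, with $K$ independent of $q$. For a holomorphic vector field, $\|v\|\lesssim y$ means that this holds on each fixed ball $\BB_R\subset\mathbb C^n$. Let $\cV_D$ be the space of real polynomial vector fields of degree at most $D$.

\subsection{Words and their errors}

For $i\ne k$ consider the following maps, which fix the coordinates not shown:
\begin{gather*}
\gt_i(c):y_i\mapsto y_i+c,\qquad \gu_{ik}(c):y_i\mapsto y_i+cy_k,\qquad \gs_{ik}(c):y_i\mapsto y_i+cy_k^2,\\
\gp_{ik}(c):(y_i,y_k)\mapsto (y_i,y_k)/(1+cy_k),\qquad \gd_i:y_i\mapsto 8y_i .
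\end{gather*}
A \emph{rotation} is a signed permutation matrix of determinant $1$. The alphabet $\cA$ consists of all $\gt_i(\pm1)$, the maps $\gd_3^{\pm1}$, $\gu_{34}(\pm1)$, $\gs_{34}(\pm\tau)$, $\gp_{34}(\pm\tau)$, the rotations fixing $e_2$, and
\[
\gW:(y_2,y_3,y_4)\mapsto(y_3,y_2,-y_4).
\]
These letters generate all rotations, so the indices $3,4$ can be changed at will.

A word $w=g_1\cdots g_m$ is applied from left to right. Its \emph{frames} are $\psi_i=g_i\circ\dots\circ g_1$ and its \emph{value} is $[w]=\psi_m$. It is a \emph{relator} if $[w]=\id$. We write $\bar w$ for the reversed word of inverse letters. Its \emph{cost} is a bound for $\|(D\psi_i)^{-1}\|$. It is \emph{tame} if $m\lesssim1$ and, for some $c>0$ independent of $q$, its frames are holomorphic on $\BB_{cQ}$ with $|\psi_i(y)|\le(1+|y|)/c$.

Replace each letter $g$ by $g\circ(\id+\epsilon v_g)$. Then $[w]$ becomes $[w]\circ(\id+\epsilon v_w)+O(\epsilon^2)$, where the \emph{error} of $w$ is
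\[
v_w=\sum_i\psi_{i-1}^*v_{g_i},\qquad \psi^*v=(D\psi)^{-1}\,v\circ\psi .
\]
If $\rr$ is a relator, then
\begin{equation}\label{coc}
v_{ww'}=v_w+[w]^*v_{w'},\qquad v_{w\rr\bar w}=[w]^*v_\rr+v_{w\bar w},\qquad v_{w\bar w}=\sum_i\psi_{i-1}^*v_{g_i\bar g_i}.
\end{equation}
The change of coordinates $\id+\epsilon h$ produces the errors $\partial h(g)=g^*h-h$.

\begin{lemma}\label{small}
Let $c$ be a bounded dyadic number with $\lesssim1$ digits. Then $\gu_{ik}(c)$ and $\gt_i(c)$ are values of tame affine words of bounded cost. For $i,k\in\{3,4,5\}$ the letter $\gW$ is not needed.
\end{lemma}
\begin{proof}
The map $\gu_{ik}(1/8)$ is conjugate to $\gu_{ik}(1)$ by $\gd_k$, and $\gu_{ik}(1/2)$ is its fourth power. The map $\gu_{ik}(cc')$ is a commutator of $\gu_{il}(c)$ and $\gu_{lk}(c')$. Halving the exponent repeatedly gives a word of length $O(m^2)$ for $c=2^{-m}$. Up to a bounded factor, each frame is a product of at most three shears of each of the sizes $O(2^{-m/2}),O(2^{-m/4}),\dots$. So the frames and their inverses are bounded. Now add the digits. Finally, $\gt_i(c)$ is a commutator of $\gu_{ik}(c)$ and $\gt_k(1)$.
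\end{proof}

\begin{lemma}\label{jets}
Fix an integer $B$.
\begin{enumerate}
\item There are boundedly many tame words $\gamma_l$, of bounded length and cost, with the following property. If $c>0$ is fixed and $X$ is holomorphic with $|X|\le1$ on $\BB_{cQ}$, then $\|X-\sum_l x_l\gamma_l^*e_3\|\lesssim Q^{-B}$, where the $x_l$ are bounded linear functionals of $X$.
\item Let $G$ range over a compact family of holomorphic germs tangent to the identity at $0$. There is a tame word of cost $\delta^{-C}$ whose value is within $O(Q^{-B})$ of $\delta^{-5}G(\delta^5y)$ on bounded balls.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cH_k$ be the space of homogeneous fields of degree $k$. For $k\ge1$ it is the sum of two non-isomorphic irreducible $SL_n$-modules, one of which is the kernel of the divergence. Hence the conjugates of the generators of $\gs$ and $\gp$ span $\cH_2$. The brackets
\[
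[y_1^k\partial_2,\,y_1y_2\partial_3]=y_1^{k+1}\partial_3,\qquad [y_1^k\partial_2,\,y_2^2\partial_2]=2y_1^ky_2\partial_2
\]
show that $[\cH_k,\cH_2]=\cH_{k+1}$ for all $k\ge0$.

(1) In the variable $y/Q$ the nonlinear letters are $\gs_{34}(\pm1)$ and $\gp_{34}(\pm1)$. Consider the span of the $B$-jets at $0$ of the fields $\gamma^*e_3$, where $\gamma$ is a word without translations. Its stabilizer is algebraic, so it contains $GL_n$ and the one-parameter groups $\gs,\gp$. The span contains $\cH_0$ and is stable under brackets with $\cH_2$. It is therefore the whole jet space. Match the $B$-jet of $X(Q\,\cdot)$ and apply Cauchy's estimates.

(2) By the same brackets, the $SL_n(\RR)$-conjugates of $\gs$ and $\gp$ generate the connected group of $B$-jets tangent to the identity. A compact set needs only boundedly many factors $\gs(\pm1),\gp(\pm1)$, with bounded conjugators. After rescaling these become $\gs(\pm\delta^5),\gp(\pm\delta^5)$, which are conjugates of letters by a contracting homothety. Approximate the conjugators by Lemma~\ref{small}.
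\end{proof}

An integer is \emph{sparse} if its digits in base $8$ are $0$ or $1$. Let $\langle i\rangle$ be the binary expansion of $i$, read in base $8$. The next lemma is a form of Prouhet's construction~\cite{Pr}.

\begin{lemma}\label{pte}
Given $k$ and $T\ge2$, there are an integer $m$ and pairwise disjoint sets $I_1^\pm,\dots,I_T^\pm$ of sparse integers, with $\#I_i^+=m+1$ and $\#I_i^-=m$, such that $\sum_{x\in I_i^\pm}P(x)$ does not depend on $i$ whenever $\deg P\le k$. All these integers are at most $T^{K}$, where $K$ depends only on $k$.
\end{lemma}
\begin{proof}
Put $T^+=T+1$ and $T^-=T$. Choose $1\le m^\pm\le(T+1)^k$ with $m^+(T^+)^k-m^-(T^-)^k=1$. Take the tuples $(\pm,b,a_0,\dots,a_k)$ with $0\le b<m^\pm$, $a_l\in\ZZ/T^\pm$ and $\sum a_l=i$. Encode each tuple by writing its entries, through $\langle\cdot\rangle$, in separate blocks of digits, and let $I_i^\pm$ be the set of codes. A power of the code of exponent at most $k$ is a sum of functions of $b$ and of at most $k$ of the $a_l$. These entries are uniformly distributed for every $i$.
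\end{proof}

The following proposition is the main tool. It says that any linear function of the errors of some relators is, up to a small remainder, the error of another relator. It is proved in Appendix~\ref{appA}.

\begin{proposition}\label{syn}
Let $\cR$ be a set of boundedly many relators, possibly using extra letters, which contains $g\bar g$ for every $g\in\cA$. Fix $D,B$ and a linear map $\cL:\cV_D^{\cR}\to\cV_D$ of norm $\lesssim1$. There is a relator $w$ in the alphabet $\cA\cup\cR$, tame with cost $\lesssim Q^{4D}$ and containing every element of $\cR$, such that for all holomorphic errors and all $P\in\cV_D^\cR$,
\[
\|v_w-\cL P\|\lesssim\max_{\rr\in\cR}\|v_\rr-P_\rr\|+Q^{-B}\|P\|+Q^{-D}\max_{g\in\cA\setminus\{\gW\}}\|v_{g\bar g}\| .
\]
\end{proposition}

\subsection{From first-order errors to perturbations}

\begin{lemma}\label{pert}
Let $\phi_{k+1}=g_k\circ\phi_k$, $0\le k<m$, be holomorphic on a fixed complex neighborhood of a real cube. Assume that $m$, $\|D\phi_k\|$ and $\|(D\phi_k)^{-1}\|$ are at most $T$, where $T\ge2$. Assume that $g_k$ is holomorphic and bounded by $T$ within distance $1/T$ of the image of $\phi_k$. Define
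\[
\tilde\phi_0=\phi_0\circ(\id+h),\qquad \tilde\phi_{k+1}=g_k\circ(\tilde\phi_k+P_k\circ\tilde\phi_k+E_k),
\]
where $P_k$ is holomorphic and at most $\epsilon$ on the same set as $g_k$, and $h,E_k$ have $C^r$ norm at most $\epsilon$ on the cube. There is $K$, depending only on $n$, $r$ and the domains, such that for $\epsilon\le T^{-K}$,
\[
\tilde\phi_k=\phi_k+D\phi_k\Big(h+\sum_{i<k}\big(\phi_i^*P_i+(D\phi_i)^{-1}E_i\big)\Big)+O_{C^r}(T^K\epsilon^2).
\]
\end{lemma}
\begin{proof}
Write $\tilde\phi_k=\phi_k+D\phi_k\,\xi_k$. Taylor's formula and Cauchy's estimates, in the Banach algebra $C^r$, give
\[
\xi_{k+1}=\xi_k+\phi_k^*P_k+(D\phi_k)^{-1}E_k+O\big(T^{K'}(\|\xi_k\|+\epsilon)^2\big).
\]
Conclude by induction on $k$.
\end{proof}

This avoids any loss of derivatives. Split a $C^r$ error $v$ as $P+(v-P)$, where $P$ is its Taylor polynomial of degree $r-1$ at a point $z$, and take $E_k=(v-P)\circ\tilde\phi_k$. By the chain rule,
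\begin{equation}\label{rem}
\|\tilde\phi_k-z\|_{C^r}\lesssim\tau\quad\Longrightarrow\quad\|E_k\|_{C^r}\lesssim\tau^r\|v\|_{C^r}.
\end{equation}

\section{A singular return map that reproduces itself}\label{s3}

\subsection{The machine and the renormalization theorem}

Let $N_0=K_jq$ and $N=N_0+q$, where $K_j$ is a large constant depending only on $n$ and $j$. We require $a\ge 2K_j+2$ and $a\ge4j$, so that $\delta\,8^N\le\delta^{1/2}$. There are three kinds of \emph{addresses}:
\begin{itemize}
\item \emph{basic} addresses: all sparse integers below $8^{N_0}$;
\item \emph{table} addresses $o_i+d$, where $d$ is basic, $o_i=8^{N-1}+8^{N_0}\langle i\rangle$ and $0\le i\le q^2$;
\item \emph{swap} addresses $8^{N-2}+d$, where $d$ is a table address.
\end{itemize}
Let $\Delta$ be a large power of $8$, depending only on $n$. The \emph{cell} $d$ is the cube $\Delta de_1+[-1,1]^n$. Define the orientation preserving involution
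\[
\Theta(y)=(\Delta y_n/\delta,\ y_2,\dots,y_{n-2},\ -y_{n-1},\ \delta y_1/\Delta).
\]
A \emph{machine} is a map
\[
F_0(\Delta de_1+\xi)=\Theta\big(\Delta\pi(d)e_1+g_d(\xi)\big).
\]
Here $\pi$ is a permutation of the addresses that moves only basic ones. The \emph{gate} $g_d$ is a rotation, $\gd_i^{\pm1}$, $\gu_{34}(\pm1)$, $\gs_{34}(\pm\frac18)$ or $\gp_{34}(\pm\frac18)$, followed by a translation in $\lambda\ZZ^n\cap[-1,1]^n$. Since $\Delta$ is large, $F_0$ embeds the union of the cells.

We impose $\pi(0)=0$ and $g_0=\id$. On a table address, $g_d=\varepsilon^{\beta(d)}$, where $\varepsilon$ changes the signs of $\xi_6,\xi_7$ and $\beta(d)\in\{0,1\}$ is the \emph{table}. On a swap address the gate is $(\xi_1,\xi_6,\xi_7)\mapsto(\xi_6,\xi_1,-\xi_7)$.

Two basic cells with identity gate are distinguished: the \emph{singular cell} $d_S$ and the \emph{exit cell} $d_E$. All other cells are \emph{ordinary}. Choose rational numbers $\rho_i^*\in(1,2)$ such that
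\begin{equation}\label{nonres}
\textstyle\sum k_i\rho_i^*\notin\ZZ\quad\text{for integers with } 0<\max|k_i|\le2D+2 .
\end{equation}
Let $m_0$ be a common denominator, and take $q$ divisible by $m_0$. For $\rho$ near $\rho^*$ and $\zeta_1>0$ put
\[
S_\rho(\zeta)=(\zeta_1^{\rho_1}/\rho_1^*,\ \zeta_1^{\rho_2}\zeta_2,\dots,\zeta_1^{\rho_n}\zeta_n),\qquad S=S_{\rho^*}.
\]
For each positive diagonal matrix $Z$ there is another one, $Z_\rho$, with $S_\rho\circ Z=Z_\rho\circ S_\rho$.

A \emph{perturbed machine} $F$ is given by $\rho$ and $C^r$ vector fields $v,\omega^-,\omega^+$ as follows. On ordinary cells, $F=F_0\circ(\id+v)$. On the exit cell $F$ is undefined. On the singular cell,
\[
F(\Delta d_Se_1+\xi)=F^+(Y),\qquad \zeta=\xi+\omega^-(\xi),\qquad Y=S_\rho(\zeta),
\]
wherever $\zeta_1>0$. Here $F^+(Y)=\Theta(\Delta\pi(d_S)e_1+Y+\omega^+(Y))$ is defined for all $Y\in[-2,2]^n$. We call such an iterate a \emph{pass} with coordinates $(\zeta,Y)$. Let $\mathcal P$ be the set of perturbed machines with
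\[
\|v\|_{C^r}\le\epsilon_0,\qquad|\rho-\rho^*|\le\epsilon_0,\qquad\|\omega^\pm\|_{C^r}\le\epsilon_1 .
\]

\begin{theorem}\label{ren}
The constants, the machine and $\epsilon_0,\epsilon_1>0$ can be chosen so that the following holds. To every $F\in\mathcal P$ one can associate $F'\in\mathcal P$ and a chart $\Phi_F$ such that:
\begin{enumerate}
\item For each $z$ in the domain of $F'$ there is a locally constant $k\ge2$ with $F^k(\Phi_Fz)=\Phi_F(F'z)$. If $z$ is in an ordinary cell, this orbit segment visits only ordinary cells.
\item If $F'$ makes a pass $(\zeta,Y)$ at $z$, the segment contains a pass $(\Lambda^-\zeta,\Lambda^+Y)$, where $\Lambda^\pm$ are diagonal matrices with entries in $[\delta^{13},\delta^3]$ that depend only on $F$. Its other passes have $\zeta_1\ge\tau^2$.
\item For every $Y\in[-2,2]^n$, the $F$-orbit of $F^+(\Lambda^+Y)$ reaches $\Phi_F(F'^+(Y))$. On the way it makes at least one pass, and all its passes have $\zeta_1\ge\tau^2$.
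\item $F$ has a periodic saddle $p_F$ in the ordinary cells, with a transverse homoclinic orbit that makes a pass. Moreover $p_F$ is homoclinically related to $\Phi_F(p_{F'})$.
\end{enumerate}
\end{theorem}

\paragraph{Calls, moves and chains.}
Suppose that the last coordinate of $g_d(\xi)$ is $\delta c+o(\delta)$ for an address $c$. Then $F_0$ sends the point to the cell $c$, where its last coordinate is close to $\delta\pi(d)$. The next iterate returns to the cell $\pi(d)$. We say that $d$ \emph{calls} $c$, with \emph{return address} $\pi(d)$. During the call, $c$ is replaced by $\pi(c)$ and $g_c$ acts through conjugation by $\Theta$. In particular, a translation by $\delta ke_n$ in the cell $c$ adds $k$ to the return address. A call of the cell $0$ is a \emph{move}: it just applies $g_d$ and passes to the cell $\pi(d)$.

A \emph{chain} is a sequence of moves through cells used nowhere else. On points $\Delta de_1+\lambda y$ a chain can perform any word of $\cA$ with bounded frames. For a nonlinear letter, it first enlarges coordinates $3,4$ from the scale $\lambda$ to the scale $8\tau$, and shrinks them afterwards.

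A chain can start at a called cell: its first gate subtracts the known base point, including the return address. It can also end as the return from a call of $c$ with return address $u$: its last cell is sent to $c$ by $\pi$, and its last gate adds $\delta ue_n$ and any other base point. Base points that are not in $\lambda\ZZ^n$ are adjusted by Lemma~\ref{small}.

\subsection{Running a word}

The \emph{slab} of an address $d$ is the region $y_5=\delta d+\delta^2\xi_5$. Its \emph{slab coordinates} are $\xi_5$ and the $y_i$, $i\ne5$. We add two involutive letters, defined on the slabs of table addresses:
\[
\gL=\varepsilon^{\beta(d)},\qquad \gV:(\xi_5,y_6,y_7)\mapsto(y_6,\xi_5,-y_7).
\]
Their errors may depend on the slab. A word is \emph{admissible} on a set if its frames are bounded there, and $\gL,\gV$ are applied only on these slabs, with bounded slab coordinates.

\begin{proposition}\label{run}
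Let $w$ be a word of length at most $Q^2$ in $\cA\cup\{\gL,\gV\}$. One can define $\pi$ and the gates on some basic addresses below $8^{N_0-5q}$, independently of the table, and an affine chart $\Phi_0$, with the following properties.
\begin{enumerate}
\item Wherever $w$ is admissible, $F_0^k\circ\Phi_0=\Phi_0\circ[w]$ for a fixed $2\le k\le\delta^{-C}$. The orbit stays within distance $\lesssim\tau$ of the centers of ordinary cells. Its cost is at most $\delta^{-C}$ times that of $w$.
\item Give the cells errors that are holomorphic and at most $1$ on the complex unit polydiscs. Then the error of $F_0^k$ in the chart $\Phi_0$ is
\[
v_w+\partial h_0([w])+\sum_i\psi_{i-1}^*n_i,\qquad\|n_i\|\lesssim\delta^{j/2-C}.
\]
Here $v_w$ comes from errors $v_g$ that depend only on the letter $g$. The fields $v_g$ and $h_0$ depend linearly on the errors of the cells, and they are $\lesssim\delta^{-C}$ on every ball $\BB_{R\sqrt Q}$. For $\gL$ and $\gV$ all bounds refer to slab coordinates.
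\end{enumerate}
\end{proposition}

\begin{proof}
We use points $\Delta ue_1+\delta xe_2+\lambda y$. The \emph{slow counter} $x$ runs through a cyclic list of sparse integers. Its successor is $x^+$, and it has a label $\ell(x)$, which is the code of a letter. The \emph{fast counter} $u$ is the current cell. One block of its digits holds $\ell(x)$, and another holds a position in a routine. Marker digits keep the different families of cells apart. The chart $\Phi_0$ is this formula at the initial values of $u$ and $x$.

\emph{Step 1: the operations.} The letters of $\cA\setminus\{\gW\}$ are performed by moves. To \emph{call with argument $i$ and offset $o$}, rotate coordinate $i$ into position $n$ and add $\delta o\,e_n$. The next move undoes this. Fix three marker offsets $o_W,o_J,o_{\bar J}$.
\begin{itemize}
\item For $\gW$, multiply coordinate $3$ by $\Delta/\delta$, call with argument $2$ and offset $o_W$, and scale back. The cell $x+o_W$ is fixed by $\pi$ and has the gate $(\xi_1,\xi_3,\xi_4)\mapsto(\xi_3,\xi_1,-\xi_4)$.
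\item The \emph{jump} $\gJ$ is a call with argument $2$ and offset $o_J$. We set $\pi(x+o_J)=x^++o_J$, and the gate translates by $\delta(\ell(x^+)-\ell(x))e_n$. This advances $x$, updates the label in $u$ and fixes $y$. Its inverse $\bar\gJ$ is defined in the same way.
\item For $\gL$, multiply coordinate $5$ by $1/\lambda$, call with argument $5$ and offset $0$, and scale back. For $\gV$, also multiply coordinate $6$ by $\Delta\delta/\lambda$, and use the offset $8^{N-2}$.
\end{itemize}
The cells $x+o_W$, $x+o_J$, $x+o_{\bar J}$ are the \emph{counter cells}. Their errors depend on $x$ in an arbitrary way. The fast counter is used to remove these errors, and the slow counter is used to make all the others uniform.

\begin{claim}
There are tame routines $\hat\gW$ and $\hat\gJ$, independent of $x$ and of cost $\lesssim\delta^{-1}$, which perform $\gW$ and $\gJ$. The errors they receive from counter cells are respectively $c(x)\,\partial e_2(\gW)$ and $(c(x^+)-c(x))e_2$, up to terms $\lesssim\delta^{j/2-C}$, for some numbers $c(x)\lesssim\delta^{-C}$.
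\end{claim}
\begin{proof}[Proof of the claim]
A counter cell is visited within $O(\delta^{1/2})$ of its center. So its error may be replaced by its Taylor polynomial of degree $j$. The error of a call is then a polynomial of degree at most $j$ in $y$ and in the return address.

Apply Lemma~\ref{pte} with $k=j$ and $T\lesssim1$. Replace the $i$-th call $g\in\{\gW,\gJ,\bar\gJ\}$ of the routines by $g\bar gg\cdots\bar gg$. Take the positions of the return cells from $I_i^+$ for the calls $g$, and from $I_i^-$ for the calls $\bar g$. Now the error of such a block lies in $\cV_j$, and depends only on $g$ and $x$. All other letters receive no error from counter cells.

Let $w_x$ be the error of $\gW$ at $x$, and put $c(x)=w_x^{(3)}(0)$. Suppose that all affine relators at $x$ have zero error. The relators $\gW\gW$ and $\gW\gt_i\gW\gt'$, with $\gt'$ a translation, force $w_x$ to be constant and $(1+\gW)w_x=0$. Commutation with the sign change of coordinates $4,5$ then gives $w_x=c(x)(e_3-e_2)=c(x)\partial e_2(\gW)$.

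Suppose also that all affine relators involving jumps between $x$ and $x^+$ have zero error. Subtract the coboundary of $c(\cdot)e_2$. The remaining error of $\gJ$ is then invariant under all affine letters, so it is zero.

These are implications between linear conditions on a finite-dimensional space that does not depend on $q$. Hence $w_x-c(x)\partial e_2(\gW)$, and the corresponding difference for $\gJ$, are fixed linear functions of the errors of finitely many relators. Apply Proposition~\ref{syn} with degree $j$ and $B=aj$, and place the resulting relator before $\gW$, respectively $\gJ$. The last term in that proposition is zero here. The cost is $\lesssim Q^{4j}\le\delta^{-1}$.
\end{proof}

At the address $x$ the machine performs the letter $\ell(x)$, using $\hat\gW$ for $\gW$, and then performs $\hat\gJ$. The positions used by $\hat\gJ$ are the same for all labels. Every letter other than $\gW$ satisfies $g^*e_2=e_2$. So the terms $c(x)e_2$ add up to a coboundary.

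\emph{Step 2: the other cells.} In any other cell, $x$ enters only as a translation by $\delta x$ in a fixed direction. The cell itself depends only on the label, the position and, for $\gL$ and $\gV$, the slab. Expand its error to order $j$ in $\delta x$. The remainder is $\lesssim\delta^{j/2-C}$.

Attribute the error of each such visit to the current value of the slow counter. Part of $\hat\gJ$ runs at $x^+$ and is attributed to $x^+$. This regrouping only creates a coboundary at the two ends of the list. The total error attributed to $x$ is a polynomial in $x$ of degree at most $j$. Its coefficients depend only on $\ell(x)$ and the slab. By tameness, it is holomorphic and $\lesssim\delta^{-C}$ on the balls $\BB_{R\sqrt Q}$.

Apply Lemma~\ref{pte} with $k=j$ and $T=Q^2$. Replace the $i$-th letter $g$ of $w$ by $g\bar gg\cdots\bar gg$, using the values $x\in I_i^+$ for $g$ and $x\in I_i^-$ for $\bar g$. This defines the cyclic list. The error $v_g$ of the block does not depend on $i$. All addresses fit in the allowed range if $K_j$ is large, and the list has at most $\delta^{-1}$ elements. The remaining bounds follow from Step 1.
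\end{proof}

\subsection{Calibrating the letters}

\begin{proposition}\label{cal}
For each $g\in\cA\cup\{\gL\}$ there is a relator $w_g$ with the following properties. It is admissible on bounded sets (on the slabs if $g=\gL$), of length $\lesssim1$ and cost $\lesssim\delta^{-C}Q^{16D}$. For errors $v_g$ bounded as in Proposition~\ref{run}, there is $h\in\cV_{D+1}$, linear in these errors, such that $\|h\|\lesssim\delta^{-C}$ and the words $\hat g=w_gg$ satisfy
\[
\|v_{\hat g}-\partial h(g)\|\lesssim\delta^{-C}Q^{-D/2}.
\]
\end{proposition}

\begin{proof}
Call a term \emph{negligible} if it is $\lesssim\delta^{-C}Q^{-D/2}$. By Cauchy's estimates, each $v_g$ and each $v_{g\bar g}$ equals its Taylor polynomial of degree $D$ up to a negligible term. We always apply Proposition~\ref{syn} with $B=D$.

\emph{Affine letters.} Suppose that their errors lie in $\cV_D$ and that all affine relators have zero error. We show that the errors are coboundaries. Since translations commute, the discrete Poincar\'e lemma gives $h\in\cV_{D+1}$ with $v_{\gt_i}=\partial h(\gt_i)$. Subtract $\partial h$. A linear letter conjugates $8\ZZ^n$ into $\ZZ^n$, so its error is $8\ZZ^n$-invariant, hence constant. Add a constant to $h$ so that the homothety of ratio $8$ has zero error. It commutes with the linear letters, so their errors vanish too.

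By linear algebra, for arbitrary errors in $\cV_D$ there is a linear choice of $h$ such that each $v_g-\partial h(g)$ is a fixed linear function of the errors of finitely many relators. Proposition~\ref{syn} gives $w_g$.

From now on write $v'_w=v_w-\partial h([w])$. This does not change the error of a relator. Each $v'_g$ equals its Taylor polynomial of degree $3D$ up to a negligible term, and we use Proposition~\ref{syn} with that degree.

\emph{Nonlinear letters.} For $g=\gs_{34}(\pm\tau)$, let $\alpha$ range over the $\gt_i(1)$ and the diagonal map that multiplies $y_3$ by $64$ and the other coordinates by $8$. For $g=\gp_{34}(\pm\tau)$, let $\alpha$ range over $\gu_{34}(1)$ and the maps $\gt_i(1),\gd_i$ with $i\ne4$. In both cases no nonzero polynomial field is invariant under all the $\alpha$.

Each $\alpha'=g\circ\alpha^{-1}\circ g^{-1}$ is affine. The only non-commuting cases are $\alpha=\gt_4$ for $\gs$ and $\alpha=\gt_3$ for $\gp$. There $\alpha'$ is a product of translations and a shear, with coefficients among $\pm1,\pm\tau,\pm2\tau$. By Lemma~\ref{small} and the affine case, $\alpha$ and $\alpha'$ have words $\hat\alpha,\hat\alpha'$ with negligible $v'$. The relator $\rr_\alpha=\hat\alpha\,g\,\hat\alpha'\,\bar g$ satisfies
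\[
v_{\rr_\alpha}-v_{g\bar g}=(\alpha^*-1)v'_g
\]
up to a negligible term. The map $P\mapsto((\alpha^*-1)P)_\alpha$ has a fixed left inverse on $\cV_{3D}$. So Proposition~\ref{syn} provides a relator whose error is $-v'_g$ up to a negligible term.

\emph{The letter $\gL$.} Work in slab coordinates. Each letter of $\cA$, acting in these coordinates, is a word of bounded length in $\cA\cup\{\gV\}$, the same on every slab. So Proposition~\ref{syn} applies, at the price of a factor $\delta^{-2}$. The maps $\gL$ and $\varepsilon\gL$ are $\id$ and $\varepsilon$ in some order. Hence the errors of the relators $\gL\gL$ and $\gL\hat\varepsilon\gL\hat\varepsilon$ add up to $(3+\varepsilon^*)v'_\gL$, up to a negligible term. The operator $3+\varepsilon^*$ is invertible and does not depend on the slab. This gives $w_\gL$.
\end{proof}

\subsection{The ordinary cells}

The next proposition, proved in Appendix~\ref{appB}, provides the word that the machine will run. Reserve two basic addresses $d_1,d_2$, the \emph{doors}, and declare formally that $\gL=\id$ on their slabs. An affine map is \emph{monomial} if its linear part is a rotation times a diagonal matrix of powers of $8$.

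\begin{proposition}\label{int}
There are $\nu=\delta^C$ and a word $w_0$ in $\cA\cup\{\gL\}$, of length $\lesssim Q$, with the following properties. The word does not depend on $\pi$ or on the gates. For every choice of $\pi$ and of the basic gates there is a table such that
\[
[w_0](\nu z)=\nu F_0(z)
\]
on the complex polydisc of radius $3$ about the center of every cell. There $w_0$ has cost at most $\delta^{-C}$ and is admissible, except at one letter $\gL_*$.

This letter occurs in a subword $w_*\gL_*$ which starts on the slab of $o_0$, and $\beta(o_0)=0$. On ordinary cells $[w_*]=\id$. On the cells $d_S$ and $d_E$, the word $w_*$ leads to the slabs of $d_1$ and $d_2$ respectively, and the frame at $\gL_*$ is monomial with dyadic coefficients.
\end{proposition}

Replace every letter $g$ of $w_0$ by $\hat g$, except that $w_*\gL_*$ becomes $w_\gL\hat w_*\gL_*$. Call the result $w$. Let the machine run $w$ as in Proposition~\ref{run}, and put $\Phi=\Phi_0\circ\nu$. The remaining basic cells are defined in the next two subsections. The table is chosen last, by Proposition~\ref{int}, and nothing else depends on it. So the construction is not circular.

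Give the cells holomorphic errors of size $1$. By Propositions~\ref{run} and~\ref{cal}, on each ordinary cell the error of $\Phi^{-1}F_0^k\Phi=F_0$ is a coboundary plus a term
\begin{equation}\label{ord1}
\lesssim\delta^{-C}\big(Q^{-D/2}+Q^{16D}\delta^{j/2}\big).
\end{equation}
The coboundary comes from one holomorphic field, common to all cells. We denote it again by $h$, in the coordinates of $\Phi$.

We now fix the constants. Take $D=C_0a$ with $C_0$ large, depending only on $n$. Then $Q^{D}=\delta^{-C_0}$, so we can choose $j$, depending only on $n$, such that~\eqref{ord1} is $\lesssim\tau$. Next choose $a$ as required above. All costs are now at most $\delta^{-C}$. Finally choose $r=C_1a$ with $C_1$ so large that $\delta^{-C}\tau^r\le\tau$ for the constants $C$ that occur here and in the next subsection.

For a perturbed machine, take $h$ from the Taylor polynomials of $v$ at the centers of the cells, and put $\Phi_F=\Phi\circ(\id+h)$. On ordinary cells define
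\[
F'=\Phi_F^{-1}F^k\Phi_F=F_0\circ(\id+v').
\]
Lemma~\ref{pert} and~\eqref{rem} show that, for large $q$ and small $\epsilon_0$,
\begin{equation}\label{ord}
\|v'\|_{C^r}\le\tfrac12\|v\|_{C^r}.
\end{equation}
Note that $v'$ does not depend on $\omega^\pm$ or $\rho$.

\subsection{The singular cell}

When the simulated point is in the cell $d_S$, the first call in the block of $\gL_*$ goes to the door $d_1$. We start a subroutine there. It ends as the return from the last call of that block. It receives a monomial image of $\xi$, and must return the same image of $S(\xi)$. In this subsection the ordinary cells are regarded as exact until the final estimate.

Put $Z=\mathrm{diag}(\tau,\dots,\tau,\delta8^{N_0-1})$ and $Z'=Z_{\rho^*}$. Their entries are powers of $8$ in $[\delta^2,\tau]$. Suppose first that $\omega^\pm$ are polynomials of degree less than $r$ and norm at most $1$. The fields $Z^*\omega^-$ and $Z'^*\omega^+$ equal their Taylor polynomials $P^-,P^+\in\cV_D$ up to terms $\lesssim\delta^{-C}Q^{-D}$.

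\begin{claim}\label{ker}
The kernel of $(P^-,P^+)\mapsto P^-+S^*P^+$ consists of the pairs $(\mathsf z,-S_*\mathsf z)$ with $\mathsf z$ linear and diagonal.
\end{claim}
\begin{proof}
The field $S^*(Y^\beta\partial_i)$ is $\zeta_1^{\beta\cdot\rho^*-\rho_i^*}$ times a nonzero polynomial field. By~\eqref{nonres}, the class of this exponent modulo $\ZZ$ determines $\beta-e_i$, and it is zero only for $\beta=e_i$. Terms in different classes are linearly independent, and $S^*$ is injective. So $P^+$ is linear and diagonal, and then so is $P^-$.
\end{proof}

The fields $P^-+S^*P^+$ form a finite-dimensional space. They are sums of real powers of $\zeta_1$ times polynomials in $\zeta_2,\dots,\zeta_n$. Hence they are determined by their values on a finite set $\mathcal Z$, independent of $q$, of the following form: $z_1$ is a power $8^{-m_0k}$ with $k\ge0$, the numbers $z_2,\dots,z_{n-1}$ are integers, and $z_n\in[1,2)$ has a finite expansion in base $8$ with digits $0,1$.

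\paragraph{Drills.}
Let $z\in\mathcal Z$ and let $u\lesssim1$ be sparse. Put
\[
c=8^{N_0-1}z_n+Q^3u,\qquad z'=z+8^{1-N_0}Q^3u\,e_n,\qquad c'=(\tau z_1)^{\rho_n^*}c .
\]
Both $c$ and $c'$ are basic addresses above $8^{N_0-4q}$. Provided no value of $u$ is used twice, the $c$ are pairwise distinct. So are the $c'$, since the position of the leading digit determines $z_1$.

A chain sends the data $y$ to the point $Z(z'+\delta^5y)$ of the singular cell. It does so as the return from a call of $c$, because the last coordinate of $Zz'$ is $\delta c$. The last coordinate of $S(Zz')$ is $\delta c'$, so the singular cell then calls $c'$. A second chain starts there. The map
\[
y\mapsto\delta^{-5}DS(z')^{-1}\big(S(z'+\delta^5y)-S(z')\big)
\]
has the form treated in Lemma~\ref{jets}(2). The matrix $DS(z')$ is triangular, with powers of $8$ on the diagonal. So Lemmas~\ref{small} and~\ref{jets} let the second chain restore $y$ up to $O(Q^{-A})$, at cost $\lesssim\delta^{-C}$. We call the whole operation a \emph{drill}. Its error is
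\[
\delta^{-5}\,(Z^*\omega^-+S^*Z'^*\omega^+)(z'+\delta^5y),
\]
which is a polynomial in $u$ of degree at most $r$.

Let $\rr_z$ be the product of the drills at $z$ over a set $I_i^+$ given by Lemma~\ref{pte} with $k=r$. We use a new set at each occurrence. All occurrences of $\rr_z$ then have the same error. For the moment we treat $\rr_z$ as an exact relator.

Up to terms $\lesssim\delta^{-C}Q^{-D}$, the vector $\delta^5v_{\rr_z}(0)/\#I_i^+$ is an average of $P^-+S^*P^+$ over points that tend to $z$ as $q\to\infty$. By Claim~\ref{ker}, these averages determine $(P^-,P^+)$ modulo the kernel, through a bounded linear map. Proposition~\ref{syn} therefore gives relators $w^-,w^+$ with
\begin{equation}\label{sing1}
v_{w^-}+Z^*\omega^-=\mathsf z,\qquad v_{w^+}+Z'^*\omega^+=-S_*\mathsf z
\end{equation}
up to terms $\lesssim\delta^{-C}Q^{-D}$, for a diagonal linear field $\mathsf z$.

\paragraph{The subroutine.}
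It forms the data $y=Z^{-1}\delta^4\xi$ and performs $w^-$. It moves to the point $Zy=\delta^4\xi$ of the singular cell. This is the \emph{main pass}. It is followed by a move to $\pi(d_S)$, where the point is $Z'S(y)$. The subroutine performs $w^+$ on the data $S(y)$, rescales the result to $S(\xi)$ and returns. All the scalings are by powers of $8$.

The rescalings multiply the remainders in~\eqref{sing1} by at most $\delta^{-C}$, with $C$ independent of $C_0$. So these remainders stay $\lesssim\tau$ if $C_0$ was chosen large enough.

Now let $F$ be a perturbed machine. Put $\Lambda^-=\delta^4e^{\mathsf z}$ and $\Lambda^+=(\Lambda^-)_\rho$, where $\mathsf z$ is computed from the Taylor polynomials of $\omega^\pm$ of degree $r-1$. The orbit from $\Phi_F(\Delta d_Se_1+\xi)$ to the main pass defines $\omega'^-$ by
\[
\zeta=\Lambda^-(\xi+\omega'^-(\xi)).
\]
The orbit from $F^+(\Lambda^+Y)$ to the end of the word defines $F'^+(Y)$, and so $\omega'^+$. The identity $S_\rho\Lambda^-=\Lambda^+S_\rho$ shows that $F'$ has the required form, with the same $\rho$. The factor $e^{\mathsf z}$ cancels both diagonal terms in~\eqref{sing1}.

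Apply Lemma~\ref{pert} separately before and after the main pass. There $S$ occurs only in drills, where it is holomorphic. Every pass is within $O(\tau)$ of the center of the cell, so~\eqref{rem} applies. The defects of the drills, the difference $S_\rho-S$ and the field $v$ are further errors. We obtain
\begin{equation}\label{sing}
\|\omega'\|_{C^r}\le\tfrac14\|\omega\|_{C^r}+Q^K\big(\|v\|_{C^r}+|\rho-\rho^*|+Q^{-A}+\|\omega\|_{C^r}^2\big),
\end{equation}
where $\|\omega\|=\max\|\omega^\pm\|$. The exponent $K$ does not depend on $A$. Indeed, $A$ changes lengths and costs only by factors $\lesssim1$.

\subsection{The saddle and the proof of Theorem~\ref{ren}}

Add a cycle of cells that performs three operations: a call with argument $4$; the linear map that multiplies $\xi_3$ by $\delta^{-1}$ and the other coordinates by $\delta$; and a call with argument $3$. Both offsets are zero. Near $\xi=0$ both calls are moves, so $\xi=0$ is a periodic saddle $p_0$. Its local unstable manifold is the $\xi_3$-axis and its local stable manifold is $\{\xi_3=0\}$.

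Let $c$ be an unused basic address. The point $\delta ce_3$ of $W^u(p_0)$ calls $c$. Its earlier calls are moves, because $\delta^2c=o(\delta)$. Likewise, a return from $c$ at the point $\delta ce_4$ lies in $W^s(p_0)$. So we may start chains on $W^u(p_0)$ and end chains on $W^s(p_0)$ as we please. We add the following connections:
\begin{enumerate}
\item[(a)] from $W^u(p_0)$, through one drill at $y=0$, to $W^s(p_0)$;
\item[(b)] from $W^u(p_0)$ to the center of the cell $d_E$;
\item[(c)] from the center of the cell $\pi(d_E)$ to $W^s(p_0)$;
\item[(d)] from the door $d_2$ to $W^s(p_0)$, starting at the point that is reached when the center of $d_E$ is simulated;
\item[(e)] from $W^u(p_0)$ to the return from the last call in the block of $\gL_*$, at the point that corresponds to the center of $d_E$.
\end{enumerate}
Extend $\pi$ to a permutation of the basic addresses, and give the unused cells the identity gate. Then choose the table. The machine is now complete.

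The simulation of (b), followed by (d), is an orbit from $\Phi(p_0)$ to $p_0$. The connection (e), followed by the rest of the word and the simulation of (c), is an orbit from $p_0$ to $\Phi(p_0)$. Both visit only ordinary cells. In the coordinates of the saddles, the transition maps are monomial. By inserting rotations in the chains we make them preserve the $\xi_3$-axis, so that the intersections are transverse. We do the same for (a).

\begin{proof}[Proof of Theorem~\ref{ren}]
Put $\epsilon_1=Q^{-A/2}$. Take $A$ large, then $q$ large, and finally $\epsilon_0$ small. By~\eqref{ord} and~\eqref{sing}, $F\in\mathcal P$ implies $F'\in\mathcal P$.

Items 1--3 hold by construction. The passes other than the main one are drills, where $\zeta_1$ is close to $\tau z_1$. The relator $w^+$ contains at least one of them.

The two heteroclinic orbits depend only on $v$, so they persist for small $\epsilon_0$. The continuation of $\Phi(p_0)$ is $\Phi_F(p_{F'})$. The transition (a) is defined on a ball of radius $Q^{-K}$. There it is $Q^{K-A/2}$-close in $C^1$ to the exact one, with $K$ independent of $A$. So its transverse intersection persists if $A$ is large. This proves item 4.
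\end{proof}

\subsection{Proof of Theorem~\ref{A}}

We use Sternberg's theorem~\cite{St} with its dependence on the vector field~\cite{BLW}, in the following form. Let $X_0$ be linear near a hyperbolic singularity whose eigenvalues have no resonances. Given $r$, there is $r_0$ such that every $X$ that is $C^{r_0}$-close to $X_0$ is conjugate to its linear part on a fixed neighborhood, by a chart that tends to the identity in $C^r$ as $X\to X_0$.

Choose $\rho$ with $|\rho-\rho^*|<\epsilon_0$ such that $1,\rho_1,\dots,\rho_n$ are rationally independent. In a chart of $M$ take the vector field
\[
\dot z_0=z_0,\qquad\dot z_i=-\rho_iz_i\qquad\text{on }U=\{|z_0|\le4,\ |z_1|\le1/\rho_1^*,\ |z_i|\le2\ (i\ge2)\}.
\]
Use the coordinates $\zeta=(z_0,z_2,\dots,z_n)$ on the face $z_1=1/\rho_1^*$, and $Y_i=4^{\rho_i}z_i$ on the face $z_0=4$. The transition between these faces is $S_\rho$, and it takes the time $\log(4/\zeta_1)$.

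Away from $U$, take a flow box over an $n$-disc $\Sigma$ that contains the cells and their images. Attach disjoint flow tubes as follows.
\begin{itemize}
\item For each ordinary cell, a tube realizes $F_0$ on a neighborhood of it.
\item One tube leads from the singular cell to the face $z_1=1/\rho_1^*$, with $\zeta=\xi$.
\item One tube leads from the face $z_0=4$ back to $\Sigma$ and realizes $F_0^+$, the map $F^+$ with $\omega^+=0$.
\item One tube leads from the center of the face $z_0=-4$ to the basin of a sink.
\end{itemize}
The tubes are thickened arcs in dimension at least $4$, and all the prescribed maps preserve orientation. So the tubes exist, by the disc theorem: two equally oriented embeddings of a disc are isotopic~\cite{Pa}. Extend the result to a smooth vector field $X_0$ on $M$. Let $\Gamma$ be the branch of $W^u(\sigma)$ with $z_0>0$.

For every $X$ in a $C^{r_0}$-neighborhood $\mathcal U$ of $X_0$, the return map along the tubes is a perturbed machine $F^{(0)}\in\mathcal P$. Theorem~\ref{ren} gives $F^{(m+1)}=(F^{(m)})'\in\mathcal P$ for all $m\ge0$. We call $m$ the \emph{level}. By item 1, an orbit segment of level $m$ lifts to level $0$, and each iterate lifts to at least $2^m$ iterates. By item 2, a pass $(\zeta,Y)$ of level $m$ produces a pass of level $0$ whose first coordinate is at most $\delta^{3m}\zeta_1$.

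\emph{The separatrix.} It first meets $\Sigma$ at $(F^{(0)})^+(0)$. By item 3 with $Y=0$, its forward orbit is the concatenation of the lifts of finite segments of levels $0,1,2,\dots$. So it returns to $\Sigma$ forever and does not lie in $W^s(\sigma)$. Each of these segments contains a pass, so $\Gamma$ accumulates on $\sigma$. Hence it lies in the stable manifold of no other critical element either.

\emph{The homoclinic class.} Let $p_m$ be the lift of $p_{F^{(m)}}$, and put $p=p_0$, now meaning the lift at level $0$. By item 4, $p_m$ and $p_{m+1}$ are homoclinically related, so $H(p_m)=H(p)$. Also by item 4, $p_m$ has a transverse homoclinic orbit with a pass at which $0<\zeta_1\le2\delta^{3m}$. These orbits lie in $H(p)$ and accumulate on $\sigma$ and on $\Gamma$. This proves Theorem~\ref{A}.\qed

\section{The space of ergodic measures}\label{s4}

Fix $X\in\mathcal U$ and use its linearizing chart to define $U$. A \emph{passage} is a maximal orbit segment in $U$. Let $t_0>0$ be a lower bound for the return times to $\Sigma$.

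\begin{lemma}\label{gap}
There is $K$ such that the following holds for all $m\ge0$, with $T_m=K(m+1)$. After a passage that lasts longer than $T_m$, the orbit either converges to the sink or has no other such passage during the time $2^mt_0$.
\end{lemma}
\begin{proof}
A passage of large duration $T$ ends on a face $z_0=\pm4$, at distance $O(e^{-T})$ from its center. If the sign is negative, the orbit converges to the sink. Otherwise, for large $K$, its exit coordinate satisfies $|Y|\le\delta^{13(m+1)}$.

We may then apply item 3 of Theorem~\ref{ren} at the levels $0,1,\dots,m$ in turn, since each step multiplies $|Y|$ by at most $\delta^{-13}$. The orbit follows the lifts of these $m+1$ segments, so it returns to $\Sigma$ at least $2^m$ times. By item 2, all its passes meanwhile have $\zeta_1\ge\tau^2\delta^{13m}$. For large $K$, the corresponding passages last less than $T_m$.
\end{proof}

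\begin{proof}[Proof of Theorem~\ref{B}]
Let $\mu\ne\delta_\sigma$ be ergodic, and different from the Dirac measure of the sink. It gives no mass to the invariant manifolds of $\sigma$ or to the basin of the sink. Let $E_m$ be the union of the passages whose duration lies in $(T_m,T_{m+1}]$. Lemma~\ref{gap} and Birkhoff's theorem give $\mu(E_m)\le T_{m+1}/(2^mt_0)$.

Given $m_1$, there is a neighborhood $O$ of $\sigma$ in which every passage lasts longer than $T_{m_1}$. Then
\[
\mu(O)\le\sum_{m\ge m_1}\frac{K(m+2)}{2^mt_0}.
\]
This bound does not depend on $\mu$ and tends to $0$ as $m_1\to\infty$. That proves the first assertion.

It follows that every limit of ergodic measures different from $\delta_\sigma$ gives zero mass to $\sigma$. So $\delta_\sigma$ is isolated in $\cM_{erg}(M)$ and is not a limit of periodic measures. Since $H(p)$ contains both $\sigma$ and the orbit of $p$, the space $\cM_{erg}(H(p))$ is not connected. Finally, the average of $\delta_\sigma$ and the periodic measure of $p$ gives mass $1/2$ to $\sigma$, so it is not a limit of ergodic measures.
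\end{proof}

\appendix
\section{Appendix: Synthesis of errors}\label{appA}

\begin{proof}[Proof of Proposition~\ref{syn}]
Put $\eta=Q^{-4D}$ and $\|v\|=\max_{\rr\in\cR}\|v_\rr\|$. By~\eqref{coc}, all errors below are linear functions of the fields $v_\rr$, $\rr\in\cR$. So we may regard these fields as independent.

\emph{Step 1: measuring.} Consider indices $\iota=(\rr,b,i)$, where $\rr\in\cR\cup\{\emptyset\}$, $b\in\mathbb N^n$ with $b_1+\dots+b_n\le D$, and $1\le i\le n$. Let $h_\iota$ be the word that contracts all coordinates by $\eta$, applies a rotation sending $e_4$ to $e_i$, and translates by $b$. Put $m_\iota=h_\iota\rr\bar h_\iota$.

The frames $\psi$ of $h_\iota$ are affine, with $\|D\psi^{-1}\|\le\eta^{-1}$ and $\|D\psi\|\,\|D\psi^{-1}\|\le8$. Hence
\[
v_{m_\iota}=\eta^{-1}c_\iota+v_\iota,\qquad c_\iota=\eta\,v_{m_\iota}(0),\qquad\|v_\iota\|\lesssim\|v\| .
\]
The word $h_\iota\bar h_\iota$ contributes in the same way for every $\rr$. So the fourth components satisfy
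\begin{equation}\label{meas}
c^{(4)}_{(\rr,b,i)}-c^{(4)}_{(\emptyset,b,i)}=v_\rr^{(i)}(b).
\end{equation}

\emph{Step 2: a shear whose error hardly depends on its coefficient.} Let $t$ be dyadic, with $|t|\le Q^{-2D}$ and with digits in a fixed range of length $\lesssim1$. For the digit in position $k$, take the words $\mathsf a,\mathsf b$ of Lemma~\ref{small} for $\gu_{35}(2^{-\lfloor k/2\rfloor})$ and $\gu_{54}(2^{-\lceil k/2\rceil})$. The three words
\[
\mathsf a\mathsf b\bar{\mathsf a}\bar{\mathsf b},\qquad\mathsf b\mathsf a\bar{\mathsf b}\bar{\mathsf a},\qquad\mathsf a\bar{\mathsf a}\mathsf b\bar{\mathsf b}
\]
have the values $\gu_{34}(\pm2^{-k})$ and $\id$. Choosing one of them for each digit gives a word $U(t)$ with value $\gu_{34}(t)$. Its constituents are the same for every $t$, and the frames between them are $\id+O(Q^{-D})$. By~\eqref{coc},
\begin{equation}\label{ovh}
\|v_{U(t)\overline{U(t)}}-v_{U(0)\overline{U(0)}}\|\lesssim Q^{-D}\max_{g\ne\gW}\|v_{g\bar g}\| .
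\end{equation}

\emph{Step 3: the relator.} Let $\theta$ run over the diagonal rotations other than the identity. Take the words $\gamma_l$ of Lemma~\ref{jets}(1) for the order $B+D$. For $t=(t_{\iota l})$ define
\[
w(t)=\prod_{\iota,l}\gamma_l\Big(U(t_{\iota l})\,m_\iota\,\overline{U(t_{\iota l})}\prod_\theta\theta\,m_\iota\,\bar\theta\Big)\bar\gamma_l .
\]
It is tame, with cost $\lesssim\eta^{-1}$. The diagonal rotations, including the identity, sum to zero. Also $\gu_{34}(t)^*c=c-tc^{(4)}e_3$ for a constant field $c$. So the large constants cancel. Up to the term~\eqref{ovh}, the error of $w(t)$ is
\[
\mathcal S_t(v)=-\sum_{\iota,l}\frac{t_{\iota l}}{\eta}\,c^{(4)}_\iota\,\gamma_l^*e_3+\mathcal K_t(v),
\]
where
\[
\mathcal K_t(v)=\sum_{\iota,l}\Big[\gamma_l^*\Big(\gu_{34}(t_{\iota l})^*v_\iota+v_{U(0)\overline{U(0)}}+\sum_\theta(\theta^*v_\iota+v_{\theta\bar\theta})\Big)+v_{\gamma_l\bar\gamma_l}\Big].
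\]
These formulas make sense, and are continuous, for real $t$. We have $\|\mathcal K_t(v)\|\lesssim\|v\|$. For $P\in\cV_D^\cR$, the field $\mathcal K_t(P)$ is $\lesssim Q^D\|P\|$ on some ball $\BB_{cQ}$.

\emph{Step 4: choosing $t$.} The functionals $P\mapsto P_\rr^{(i)}(b)$ form a basis of the dual of $\cV_D^\cR$. Let $(P^\iota)$ be the dual basis. By Lemma~\ref{jets}(1) there are $x_{\iota l}(t)$, continuous in $t$ and $\lesssim Q^D$, such that
\[
\Big\|(\cL-\mathcal K_t)P^\iota-\sum_lx_{\iota l}(t)\gamma_l^*e_3\Big\|\lesssim Q^{-B}.
\]
Define
\[
t'_{(\rr,b,i)l}=-\eta\,x_{(\rr,b,i)l}(t),\qquad t'_{(\emptyset,b,i)l}=\eta\sum_{\rr\in\cR}x_{(\rr,b,i)l}(t).
\]
Since $|t'|\lesssim Q^{-3D}$, the map $t\mapsto t'$ sends the cube $|t|\le Q^{-2D}$ into itself. It has a fixed point by Brouwer's theorem. There, by~\eqref{meas},
\[
\mathcal S_t(v)=\sum_{\rr,b,i}v_\rr^{(i)}(b)\,(\cL-\mathcal K_t)P^{(\rr,b,i)}+\mathcal K_t(v)
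\]
up to a term $\lesssim Q^{-B}\|v\|$. Hence $\|\mathcal S_t(v)\|\lesssim\|v\|$ for all $v$, and $\|\mathcal S_t(P)-\cL P\|\lesssim Q^{-B}\|P\|$. Rounding $t$ to precision $\eta Q^{-B}$ preserves both estimates. Write $v=P+(v-P)$ and add~\eqref{ovh}.
\end{proof}

\section{Appendix: A word that evaluates the machine}\label{appB}

\begin{proof}[Proof of Proposition~\ref{int}]
We work in the coordinates $z=y/\nu$, starting on complex polydiscs of radius $4$. We use $\lesssim1$ maps of the types $\gt,\gu,\gs,\gp,\gd$, rotations and \emph{lookups}. A lookup applies to a coordinate equal to $d/\delta+O(1)$, with $d$ a table address. It changes the signs of two other coordinates if $\beta(d)=1$. Only boundedly many maps $\gp$ are used, and they act on bounded coordinates.

All intermediate values will be at most $\delta^{-C}$, and all intermediate Jacobians will lie between $\delta^C$ and $\delta^{-C}$. We choose $\nu$ so that the values of $y$ are bounded. Cauchy's estimates then bound the cost by $\delta^{-C}$ on the polydiscs of radius $3$.

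These maps are written in letters as follows.
\begin{itemize}
\item For $\gt$ and $\gu$, use Lemma~\ref{small}.
\item For $\gs_{ik}(c)$, with $c$ a fixed dyadic number, contract the $i$-th coordinate, repeat $\gs_{ik}(\pm\tau)$ boundedly many times, and expand again.
\item For $\gp_{ik}(c)$, expand both coordinates by $1/\nu$, repeat $\gp_{ik}(\pm\tau)$ exactly $|c|Q$ times, and contract again.
\item A lookup is $\gL$, conjugated by a rotation and by the scaling of one coordinate by $\delta^2/\nu$.
\end{itemize}
The total length is $\lesssim Q$.

\emph{Step 1: conditional maps.} Let $b\in\{0,1\}$. Suppose that we can apply $\theta^b$, for sign changes $\theta$ of two coordinates. Each one-parameter group $g(c)$ among $\gt,\gu,\gs,\gp$ is reversed by such a $\theta$. The sequence
\[
g(c/2),\quad\theta^b,\quad g(-c/2),\quad\theta^b
\]
then has the value $g(c)^b$. Nesting this once gives $g(c)^{bb'}$.

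Rotations are products of shears. The sequence $\gt_k(1),\gp_{ik}(-\frac12),\gt_k(-2),\gp_{ik}(\frac14)$ maps $(z_k,z_i)$ to $(4z_k,2z_i)$. Near the origin it stays away from the poles, and we first contract both coordinates unconditionally by a fixed power of $8$. The sequence $\gu_{ki}(1),\gu_{ik}(-\frac12),\gu_{ki}(-2),\gu_{ik}(\frac14)$ maps $(z_k,z_i)$ to $(2z_k,z_i/2)$. The product of the two is $\gd_k$. Thus every gate can be applied conditionally.

\emph{Step 2: reading digits.} A coordinate \emph{holds} the sparse integer $d$ if it equals $\Delta(d+e)$ with $|e|\le1/50$. Write $b_i(d)$ for the digits of $d$. If no digit above position $i$ is nonzero, then $z_k/(\Delta8^i)$ is within $1/6$ of $b_i(d)$. The integer polynomial
\[
\chi(z)=\sum_{l>m}\binom{2m+1}{l}z^l(1-z)^{2m+1-l}
\]
is within $(7/9)^m$ of $b\in\{0,1\}$ on the disc $|z-b|\le1/6$. Choose $m=O(\log(1/\delta))$ so that this is at most $\delta^2$. The coefficients of $\chi$ are then at most $\delta^{-C}$.

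We can add $c\,z_k^l$ to another coordinate. Polarization of $\gs$ gives $z_i\mapsto z_i+z_kz_{i'}$. Commutators with halved exponents, as in Lemma~\ref{small}, give $z_i\mapsto z_i+z_k^lz_{i'}$. A commutator with $\gt_{i'}(c)$ finishes the task. For $|z_k|\le2$ the intermediate values grow by at most $2^{O(l)}(1+|c|)$.

We will have $\beta(o_0)=0$ and $\beta(o_1)=1$. Add
\[
\delta^{-1}\big(o_0+(o_1-o_0)\chi(z_k/(\Delta8^i))\big)
\]
to a bounded coordinate, perform a lookup there, and subtract the same quantity. The net effect is exactly a sign change conditional on the leading digit.

Conditional translations now transfer digits one by one to another bounded coordinate, in reversed order. Write the digit there conditionally on the source. It is now the leading digit of the target, so erase it from the source conditionally on the target. In this way we can expose any digit, use it, and put the higher digits back. So we can act conditionally on any $b_i(d)$. We can also move $d$ to any other coordinate. These operations are exact.

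\emph{Step 3: reading the table.} Let $f_0=0$, $f_1=1$ and $f_2,f_3,\dots$ be at most $q^2$ Boolean functions of the basic addresses. Set $\beta(o_i+d)=f_i(d)$. Extend each $f_i$ by zero to the other addresses. Then $f_i(d)$ is the table entry at the address
\[
(1-b_{N-1}(d))(o_i+d)+b_{N-1}(d)\,o_0 .
\]
This address is a quadratic polynomial in the digits of $d$. By Steps 1 and 2 we can write it in a bounded coordinate, perform a lookup, and erase it. So we can act conditionally on $f_i(d)$.

The indicator of the table cells is $b=b_{N-1}-b_{N-2}$. Using the address $b\,d+(1-b)o_0$, we can act conditionally on $\beta(d)$ when $d$ is a table address. Thus the table does not have to contain a second description of itself. Swap cells are recognized by $b_{N-2}$.

At any time we need at most ten coordinates: one holding an address, at most three being modified or holding a second address, and at most six for the auxiliary addresses, the transferred digits and the sign changes. The latter are restored after use.

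\emph{Step 4: the word.} The functions $f_i$ are the indicators of $d_S$ and $d_E$, the indicators of the finitely many types of gates, the binary digits of the positive and negative parts of the translations, and the digits of $\pi$ and $\pi^{-1}$. There are $O(q)$ of them. Initially the first coordinate holds $d$. Proceed as follows.
\begin{enumerate}
\item Write $o_0/\delta$ in coordinate $5$ and scale it to the slab. The word $w_*$ changes this address to $d_1$ if $d=d_S$, and to $d_2$ if $d=d_E$. Apply $\gL_*$, and undo the preceding operations.
\item Go through the types of gates and the digits of the translations, applying each one conditionally. Include $\varepsilon^{\beta(d)}$ for table cells and the gate of the swap cells. Before each elementary map, move $d$ out of the coordinates on which it acts.
\item Write $\pi(d)$ in another coordinate, using the digits of $d$ and those of $\pi$. Erase $d$ in the same way, using $\pi^{-1}$. Move $\pi(d)$ to the first coordinate.
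\item Apply the monomial map $\Theta$.
\end{enumerate}
Apart from the addresses and the temporary quantities of Step 2, the coordinates stay bounded by a constant depending only on $n$. We choose $\Delta$ larger than $50$ times this constant. The value of the word is $F_0$, and the word does not depend on the functions $f_i$.
\end{proof}

\end{document}
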